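# Attached Shock-Fronts in Three-Dimensional Steady Potential Flow past Non-Circular Cones

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a uniform supersonic stream of polytropic gas past a smooth cone whose cross-section is strictly star-shaped about the stream direction. The cone need not be convex, symmetric, or close to circular. For every supersonic Mach number, we construct a global curve of piecewise smooth conical flows past the dilations of the cross-section, each with one attached shock-front. The curve starts at the Mach cone and continues until the crossflow becomes sonic on the body or the shock-front becomes normal to the stream. For slender cones, we prove uniqueness among flows that stay away from these two limits. Their shock-front is strictly convex, and its position and strength are determined to leading order by the area of the cross-section. For large Mach numbers, we prove existence for cones of any opening under an explicit slope condition with a sharp constant. In that regime we also show that non-axisymmetric flows past circular cones bifurcate from the classical self-similar family.

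## 1. Introduction

We construct attached shock-fronts in steady potential flow past non-circular cones in $\mathbb R^3$. The velocity $u=\nabla\Phi$ and the density $\rho$ satisfy
$$\operatorname{div}(\rho\nabla\Phi)=0, \tag{1.1}$$
and Bernoulli's law determines the sound speed $c$:
$$c^2=\rho^{\gamma-1}=c_\infty^2+\tfrac{\gamma-1}{2}\,(1-|\nabla\Phi|^2),\qquad \gamma>1. \tag{1.2}$$
The upstream velocity is normalized to $e=(1,0,0)$, so the upstream Mach number is $M=1/c_\infty>1$.

For a circular cone aligned with the stream, the self-similar solutions solve an ordinary differential equation (Taylor–Maccoll [22], Courant–Friedrichs [10]). They form a one-parameter family, represented by the apple curve, which runs from the Mach cone through the weak and strong shocks to the normal shock. For any other cone, the problem is a free boundary problem for a quasilinear equation of mixed type. The equation is elliptic where the *crossflow*, the part of the velocity perpendicular to the ray from the vertex, is subsonic. An existence and uniqueness theorem for nonlinear conical flow was already named as the goal by Giese–Cohn [15].

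Most rigorous work concerns perturbations of the circular flow. Chen–Fang [4] proved the conditional stability of the transonic shock-front under axisymmetric perturbations at large Mach number. For further stability results, see Xu–Yin [25], Li–Witt–Yin [18], Chen–Li [8], and Chen–Kuang–Zhang [6]. The closest result to ours is that of S. Chen [7], who constructed conical flows past cones that differ slightly from a circular one. Delta wings with shocks attached along the edges were studied by Chen–Yi [9]. Other conical wings have been treated for the Chaplygin gas, where the shock location is known in advance; see Long [21] and Han–Long–Yuan [17]. To our knowledge, no existence theorem was available for a polytropic gas and a smooth cone far from circular, even a slender one.

We prove that every smooth strictly star-shaped cross-section has an analogue of the apple curve, for all $M>1$ and $\gamma>1$. In particular, as the cone widens inside the critical circular cone, the only obstruction to continuing the flow is a sonic point of the crossflow on the body. This parallels the classical theory of subsonic flow past a profile [2]. We show that the obstruction is absent for all slender cones. At large Mach number it is absent for thick cones below a sharp slope threshold, and it does occur above that threshold. Our asymptotics for slender cones justify the leading-order shock law suggested by the formal theories of Lighthill [19] and Ward [24]. We do not treat supersonic crossflow, and we prove uniqueness only for slender cones.

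The proofs rest on a priori estimates that require no smallness. We locate the shock-front by sweeping with the circular flows. We propagate ellipticity from the body by conical versions of the interior and shock principles of Elling–Liu [13, 14]; see also Chen–Feldman [5] for large-data estimates in shock reflection. A cubic energy identity shows that supersonic flows with convex shock-fronts are nondegenerate, provided their axial velocity is at least sonic. Power-type test functions were used for conical flows on fixed domains by Long [20]. The flows are then continued by the analytic method of Dancer [11] and Buffoni–Toland [3].

Section 2 describes the circular flows, and Section 3 states the results. Section 4 contains the a priori estimates, and Section 5 treats the linearized problem. The main theorem is proved in Sections 6–7. Section 8 deals with large Mach numbers.

## 2. Conical Flows and Self-Similar Shocks past Circular Cones

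### 2.1. Conical variables

Let $\xi=(x_2,x_3)/x_1$, with polar coordinates $(r,\vartheta)$. Set
$$\theta=\arctan r,\qquad \beta=\sqrt{M^2-1},\qquad R_0=1/\beta .$$
The Mach cone is $\{r=R_0\}$. Write $\Phi=x_1(1-W(\xi))$, and let $J$ be the $2\times3$ matrix $(-\xi,\ I)$. Then
$$u=(1-W)e-J^\top DW,\qquad p:=Ju=-(1-W)\xi-(I+\xi\otimes\xi)DW. \tag{2.1}$$
Equation (1.1) becomes
$$\operatorname{div}(\rho p)+2\rho u_1=-\frac{\rho}{c^2}\,A:D^2W=0,\qquad A=c^2(I+\xi\otimes\xi)-p\otimes p. \tag{2.2}$$

We also identify $\xi$ with the point $x/|x|$ of the unit sphere. The radial velocity is $\phi=(1-W)\cos\theta$, and the crossflow is its spherical gradient $v=\nabla\phi$. On the sphere, (1.1) reads
$$\operatorname{div}(\rho\nabla\phi)+2\rho\phi=0. \tag{2.3}$$
Since $A=J(c^2I-u\otimes u)J^\top$ and $J^\top$ has range $x^\perp$, the matrix $A$ is positive definite exactly when
$$P:=|v|^2-c^2<0.$$

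### 2.2. Shock relations

For a closed radial graph in the $\xi$-plane, let $\nu$ be the outer normal and $\tau$ the counterclockwise tangent. Put $h=\xi\cdot\nu>0$ and $k=\xi\cdot\tau$. The cone over the curve has inner unit normal $n=(h,-\nu)/\sqrt{1+h^2}$. Let $T$ be the unit tangent of its trace on the sphere. Then $a:=e\cdot n$ and $e_T:=e\cdot T$ satisfy
$$a=\frac h{\sqrt{1+h^2}},\qquad e_T^2=\sin^2\theta-a^2=\frac{k^2}{(1+h^2)(1+r^2)}. \tag{2.4}$$

A compressive shock requires $a>c_\infty$, that is, $h>R_0$. The tangential velocity is continuous. The downstream normal velocity is the unique $b=b(a)\in(0,a)$ with
$$\rho b=\rho_\infty a,\qquad c^2=c_\infty^2+\tfrac{\gamma-1}2(a^2-b^2).$$
It is analytic in $a$ and satisfies $b<c$. With $\sigma=a-b$, differentiation gives
$$L:=\frac{\sigma'}{\sigma}=\frac{c^2+ab}{a(c^2-b^2)},\qquad \frac{\rho'}{\rho}=\frac{a^2-b^2}{a(c^2-b^2)}. \tag{2.5}$$
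Expanding the mass flux about its sonic maximum gives $\sigma\sim\frac4{\gamma+1}(a-c_\infty)$ as $a\downarrow c_\infty$.

Since $u=e-\sigma n$ behind the shock, the shock conditions are
$$W=0,\qquad DW=-\Sigma(h)\nu,\qquad\text{where }\ \Sigma(h):=\frac{\sigma(a)}{\sqrt{1+h^2}}<\frac h{1+h^2}. \tag{2.6}$$
We extend $\Sigma$ continuously by zero for $h\le R_0$.

### 2.3. Circular cones

For radial $W$, put $f=-W'$. Then $u_1=1-W-rf$, and the radial component of $p$ is $p_r=f-ru_1$. The flow behind the shock $\{r=R\}$ solves
$$\big(1+r^2-p_r^2/c^2\big)f'=-f/r,\qquad W(R)=0,\quad f(R)=\Sigma(R). \tag{2.7}$$

**Lemma 2.1.** *For $R>R_0$, the solution $W_R$ of (2.7) extends inward to a first zero $r_b(R)\in(0,R)$ of $p_r$. This zero is simple, so $r_b$ is analytic. On $[r_b,R]$ we have $P<0$, $c>c_\infty$, $0<f<r$, $f'<0$, and $0<1-u_1\le Rf$.*

*Proof.* While $f>0$, $p_r\le0$, and $P<0$, we have $f'<0$, $u_1\ge f/r$, and $\phi>0$. Also $|v|=-p_r\cos\theta$, and
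$$(|u|^2/2)'=p_rf'\ge0,\qquad (p_r\cos\theta)'=f'/\cos\theta-\phi\cos^2\theta<0.$$
Thus, as $r$ decreases, $f$ and $c$ increase while $|v|$ decreases. Since $f(R)\le f\le ru_1<r$, the solution cannot approach the axis. It therefore continues to a simple zero of $p_r$. The last inequality follows from $W\le(R-r)f$. ∎

Thus $W_R$ is the flow past the circular cone of radius $r_b(R)$. The critical, or detachment, radius is $r_*:=\sup_R r_b(R)$.

We extend $W_R$ by zero for $r>R$, and by
$$W_R=1-\big(1-W_R(r_b)\big)\sqrt{\frac{1+r^2}{1+r_b^2}}\qquad\text{for } r<r_b. \tag{2.8}$$
The extension is $C^{1,1}$ in $\{r\le R\}$. In $\{r<r_b\}$ it is strictly concave and has $p=0$.

**Lemma 2.2.** *As $R\downarrow R_0$, we have $r_b\to0$, $u\to e$ uniformly, and*
$$\Sigma(R)\sim\frac{3(\gamma+1)M^4}{2\beta}\,r_b^4,\qquad R-R_0\sim\frac{3(\gamma+1)^2M^8}{8\beta^5}\,r_b^4 .$$
*Moreover, $W_R\le Cr_b^2\log(C/r)$ for $r\le R$, and, locally uniformly in $(0,R_0)$,*
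$$W_R/r_b^2\to V(r):=\int_r^{R_0}\sqrt{z^{-2}-\beta^2}\,dz .$$

*Proof.* Put $f_S=\Sigma(R)$ and
$$Y=r^{-2}-\beta^2,\qquad Z=\frac Y{f^2},\qquad G=\frac1f\Big(M^2-\frac{p_r^2}{r^2c^2}\Big).$$
With $f$ as the independent variable, (2.7) becomes $dZ/df=2G/f^2$. We have
$$p_r/r=-1+W+(1+r^2)f/r\in[-1,0],\qquad c^2=c_\infty^2+(\gamma-1)(W+rf)+O(f^2).$$
Hence $0\le G\le C/r$, and $G\to G_0:=(\gamma+1)M^4/\beta$ when $r,R\to R_0$ and $f\to0$. At the shock, $Y=a^{-2}-M^2\sim-G_0f_S/2$.

As long as $f\le f_S^{2/3}$ and $r\ge R_0/2$, we obtain $|Z|\le C/f_S$, so $|Y|\le Cf_S^{1/3}$. Thus $r=R_0+o(1)$ throughout this stage, and $f$ reaches $f_S^{2/3}$ before $p_r$ vanishes. At that point
$$Z=(1+o(1))\,\frac{3G_0}{2f_S}. \tag{2.9}$$
Afterwards $Z$ is nondecreasing and $1/r\le\beta+f\sqrt Z$, so
$$0\le d\sqrt Z/df\le Cf_S^{1/2}f^{-2}+C/f.$$
The remaining change of $\sqrt Z$ is $O(f_S^{-1/6})$. Therefore (2.9) holds all the way to the body.

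Since $f<r$, we have $Z\le f^{-4}$. Hence $f\to0$ and $u\to e$ uniformly. On the body $f=r_bu_1$, so $r_b\to0$ and $Z\sim r_b^{-4}$. This gives the first formula, and $Y(R)\sim-2\beta^3(R-R_0)$ gives the second. Finally, $f/r_b^2=(1+o(1))\sqrt{Y_+}+o(1)$ on $[r_b,R]$. Integration and (2.8) give the statements about $W_R$. ∎

## 3. Free Boundary Problem and Main Theorem

Let $g$ be any smooth positive function on the circle $\mathbb T$. The body is the cone $\{x_1>0,\ \xi\in\overline B\}$ with cross-section $B=\{r<g(\vartheta)\}$.

**Problem I (Free boundary problem).** Find a smooth curve $S=\{r=s(\vartheta)\}$ with $s>g$, and a function $W\in C^\infty(\overline\Omega)$ on $\Omega=\{g<r<s\}$, such that

- equation (2.2) holds and $P<0$ in $\overline\Omega$;
- the slip condition $p\cdot\nu=0$ holds on $\partial B$;
- $h>R_0$ and (2.6) hold on $S$.

We call a solution a *flow past $B$*, and we extend $W$ by zero outside $S$. A flow is a global, piecewise smooth weak solution of (1.1)–(1.2) with one compressive shock-front attached to the vertex. It is called *$\delta$-regular* if
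$$\max s\le1/\delta\qquad\text{and}\qquad P\le-\delta\ \text{ on }\partial B. \tag{3.1}$$
Convergence of flows refers to the $C^{2,1/2}$ topology described in Section 5.

**Theorem 3.1 (Main theorem).** *Let $\gamma>1$, $M>1$, and $g$ be arbitrary. There is a continuous curve $\varsigma\mapsto(t,s,W)$, $0<\varsigma<\infty$, where $t>0$ and $(s,W)$ is a flow past $tB$, with the following properties.*

*(i) As $\varsigma\to0$, we have $t\to0$, and $s\to R_0$ and $u\to e$ uniformly.*

*(ii) As $\varsigma\to\infty$,*
$$\min\Big\{\frac1{\max s},\ \ 1-\max_{\partial(tB)}\frac{|v|}c\Big\}\to0.$$

*(iii) Either the curve contains a flow past $tB$ for every $0<t<r_*/\max g$, or $s$ stays bounded and $\max_{\partial(tB)}|v|/c\to1$ as $\varsigma\to\infty$.*

At a maximum point of $s$ we have $h=\max s$. So $\max s\to\infty$ means that the shock-front becomes a normal, transonic shock along a generator. This is how the circular family ends.

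**Theorem 3.2 (Slender cones).** *Let $\gamma>1$, $M>1$, and $g$ be arbitrary, and let $0<\delta\le\delta_0:=\frac12\min\{c_\infty^2,\beta\}$. For all sufficiently small $t>0$ there is exactly one $\delta$-regular flow past $tB$. Its shock curve has positive curvature. With $m=|B|/\pi$, as $t\to0$, uniformly on $S$,*
$$s-R_0\sim\frac{3(\gamma+1)^2M^8}{8\beta^5}\,m^2t^4,\qquad \frac{\rho-\rho_\infty}{\rho_\infty}\sim\frac{3(\gamma+1)M^6}{2\beta^2}\,m^2t^4. \tag{3.2}$$

**Theorem 3.3 (Thick cones).** *Let $\gamma>1$, and put $\displaystyle \Lambda(g)=\max_{\mathbb T}\frac{g'^2}{g^2(1+g^2)}$.*

*(i) If $\Lambda(g)<\frac{\gamma-1}2$, there is a flow past $B$ for every sufficiently large $M$, and $s\to g$ uniformly as $M\to\infty$.*

*(ii) If $\Lambda(g)>\frac{\gamma-1}2$, then for each $R$ there is no flow past $B$ with $s\le R$ once $M$ is large. For large $M$, the curve constructed in Theorem 3.1 stays in $\{t<1\}$, and its crossflow becomes sonic on the body as $\varsigma\to\infty$.*

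For example, if $\gamma=7/5$, part (i) covers every centered elliptic cone of axis ratio at most $3/2$, whatever its opening.

**Theorem 3.4 (Symmetry breaking).** *Let $\gamma>1$, and let $M$ be sufficiently large. There is $R_c$, larger than the first critical point of $r_b$, such that $W_{R_c}$ is a limit of non-axisymmetric flows past circular cones aligned with the stream.*

## 4. A Priori Estimates

### 4.1. Comparison with the circular flows

**Lemma 4.1.** *Every flow satisfies $0<W<1$ on $\overline\Omega\setminus S$, and*
$$|DW|\le|u|\le C(\gamma),\qquad \phi\ge\min_S\cos\theta,\qquad c^2\ge\frac{2c_\infty^2+(\gamma-1)\sin^2\theta}{\gamma+1}.$$

*Proof.* The first bound follows from $c^2>0$. At an extremum of $W$ on $\partial B$, the slip condition reads $(1+h^2)W_\nu=-(1-W)h$. Since $W>0$ just inside $S$, the maximum of $W$ lies on $\partial B$, and Hopf's lemma gives $W<1$. The same relation then excludes a minimum on $\partial B$, so $W>0$ away from $S$.

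Thus $0<\phi\le\cos\theta$. By (2.3), $\phi$ is a strict supersolution with zero normal derivative on the body. Its minimum therefore lies on $S$. The last bound follows from (1.2) and $|u|^2\le\cos^2\theta+c^2$. ∎

**Lemma 4.2.** *Let $W$ be a flow past $B$.*

*(a) If $\max g<r_b(R)$ and $W\le W_R$ on $\overline\Omega$, then $W<W_R$ there.*

*(b) If $r_b(R)<\min g$ and $W_R\le W$ on $\{g\le r\le R\}$, then $W_R<W$ there.*

*Suppose instead that $\max\{\max g,r_b(R)\}<r_0<R_0$. Then both conclusions hold on the parts of these sets in $\{r\ge r_0\}$, provided the inequality holds there and is strict on $\{r=r_0\}$.*

*Proof.* Let $z\ge0$ be the difference of the two functions, on the set where they are compared. The equations and the concavity of (2.8) give
$$A[W]:D^2z\le C(|Dz|+z).$$
By the strong maximum principle [16, Theorem 9.6], $z$ is positive or identically zero in each component of the interior.

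At a zero of $z$ on $\partial B$, we have $Dz=z_\nu\nu$ with $z_\nu\ge0$. In case (a), $z$ is a strict supersolution near $\partial B$. Both functions satisfy $p\cdot\nu=0$ there, so $z_\nu=0$, contrary to Hopf's lemma. In case (b), the point has $r<R$ because $W>0$ on $\partial B$, and
$$0=p[W]\cdot\nu=p[W_R]\cdot\nu-(1+h^2)z_\nu<0.$$
Thus $z$ has no zero on $\partial B$. Every component reaches $\partial B$, so $z$ has no interior zero.

At any remaining zero, $S$ is tangent to $\{r=R\}$. Then (2.6) gives $Dz=0$, again contrary to Hopf's lemma. The last assertion is proved in the same way, with $\{r=r_0\}$ in place of $\partial B$. ∎

The strict inequalities are open conditions on $R$, and the weak ones are closed. Also, $\min s>R_0$, so Lemma 2.2 gives the inequality in (b) for $R$ near $R_0$. Varying $R$ continuously, we obtain
$$r_b<\min g\ \text{ on }(R_0,R)\quad\Longrightarrow\quad W\ge W_R,\ \ s\ge R; \tag{4.1}$$
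$$W\le W_{R_1},\ \ r_b>\max g\ \text{ on }(R,R_1]\quad\Longrightarrow\quad W\le W_R,\ \ s\le R. \tag{4.2}$$

### 4.2. Ellipticity

**Lemma 4.3.** *For each $\varepsilon>0$ there is $\eta=\eta(\varepsilon,\gamma)>0$ such that every flow with $\phi,c\ge\varepsilon$ has the following properties.*

*(a) If $\|\chi\|_{C^2(\mathbb S^2)}\le\eta$, then $P+\chi$ has no local maximum in $\Omega$ at a point where $P\ge-\eta$.*

*(b) The maximum of $P$ over $\overline\Omega$ is not attained at a point of $S$ where $P\ge-\eta$, $a\ge\varepsilon$, and $c^2-b^2\ge\varepsilon$.*

*Proof.* We work on the sphere. Put $\Gamma=\frac{\gamma+1}2$, $H=\nabla^2\phi+\phi I$, and $\mathsf a=c^2I-v\otimes v$. Then $\mathsf a:H=0$, the tensor $\nabla H$ is totally symmetric, and $P=\Gamma|u|^2-\phi^2+\mathrm{const}$. Hence
$$\tfrac12\nabla P=\Gamma Hv-\phi v. \tag{4.3}$$
Differentiate again, and use the derivative of $\mathsf a:H=0$ along $v$. This gives
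$$\tfrac12\,\mathsf a:\nabla^2P=\Gamma\big[(\gamma-1)H(v,v)\operatorname{tr}H+2|Hv|^2-2\phi H(v,v)+\mathsf a:H^2\big]-\mathsf a(v,v)+\phi^2\operatorname{tr}\mathsf a .$$

At a point as in (a), take the first axis along $v$. By (4.3) and the equation,
$$\mathsf a=\operatorname{diag}(0,c^2)+O(\eta),\qquad H=\operatorname{diag}(\phi/\Gamma,0)+O(\eta).$$
The bracket is then $O(\eta)$, so $\frac12\mathsf a:\nabla^2(P+\chi)=c^2\phi^2+O(\eta)>0$. This proves (a).

On $S$ we have $v=e_TT+bn$. Since $\partial_Tn$ is parallel to $T$, differentiating $u=e-\sigma(a)n$ along $S$ gives $H_{Tn}=Le_TH_{TT}$. The equation then gives
$$(c^2-b^2)H_{nn}=(2bLe_T^2-c^2+e_T^2)H_{TT}.$$
At a point as in (b), $e_T^2=c^2-b^2+O(\eta)>0$. So $\partial_TP=0$ means $\Gamma(1+bL)H_{TT}=\phi$. Substituting in (4.3) and using (2.5), we find
$$\tfrac12\partial_nP=\frac{\phi c^2}{1+bL}\Big(L-\frac b{c^2-b^2}\Big)+O(\eta)=\frac{\phi c^4}{a(1+bL)(c^2-b^2)}+O(\eta)>0.$$
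Since $n$ points into $\Omega$, this proves (b). ∎

### 4.3. Hölder estimate for the velocity

We use the estimate of Morrey and Nirenberg [16, §12.1]. A bounded Lipschitz planar map $F$ on the unit disc satisfying
$$|DF|^2\le K\det DF+K' \tag{4.4}$$
has an interior Hölder bound depending only on $K$, $K'$, and $\sup|F|$.

**Lemma 4.4.** *Consider a flow with $s\le N$ and $\|(\log g)'\|_{C^1}\le N$. Let $\mathcal D$ be a disc of radius $d\le N\min g$, with $N^{-1}I\le A\le NI$ on $\mathcal D\cap\Omega$. Assume one of the following:*

1. *$\mathcal D\subset\Omega$.*
2. *$\mathcal D$ is centered on $\partial B$ and does not meet $S$.*
3. *$\mathcal D$ is centered on $S$ and does not meet $\partial B$, and on $S$ we have $h,\Sigma(h)\ge1/N$ and $|\Sigma'(h)|\le N$.*

*Then $|DW(\xi)-DW(\xi')|\le C(|\xi-\xi'|/d)^\alpha$ for $\xi,\xi'\in\overline\Omega$ within $d/C$ of the center. Here $C$ and $\alpha>0$ depend only on $N$ and $\gamma$.*

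*Proof.* The equation implies $|D^2W|^2\le-K\det D^2W$, which settles case 1.

In the other cases we choose $F=\mathcal T(\xi,W,DW)$ whose first component vanishes on the boundary. Here $\mathcal T$ is a uniformly bi-Lipschitz $C^1$ diffeomorphism in its last argument, and its other derivatives are $O(1/d)$. In case 2, take $F=(p\cdot\nu,\,p\cdot\tau)$, with $\nu,\tau$ extended to be constant on rays.

In case 3, extend $\Sigma$ from the range of $h|_S$ to a function $\tilde\Sigma$ with values in $[1/(2N),1]$ and bounded derivative. Let $\chi$ be a nondecreasing cutoff, equal to $0$ near $0$ and to $1$ on $[1/N,\infty)$. The map
$$q\mapsto q\Big[1+\chi(|q|)\Big(\frac1{\tilde\Sigma(-\xi\cdot q/|q|)}-1\Big)\Big]$$
is a diffeomorphism of each ray, and it sends $DW$ to $-\nu$ on $S$. Let $(q_r,q_\vartheta)$ be the polar components of the image of $DW$. On $S$ we have $q_r+\sqrt{1-q_\vartheta^2}=0$ and $q_\vartheta^2\le1-N^{-4}$. Take $F=(q_r+\omega(q_\vartheta),\,q_\vartheta)$, where $\omega$ smoothly extends the square root from this range.

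Now flatten the boundary by a bi-Lipschitz change of variables, and rescale by $d$. With a suitable orientation, $F$ satisfies (4.4) on a half-disc. Reflect its first component oddly and its second evenly. The extension is Lipschitz and still satisfies (4.4). The interior estimate applies, and inverting $\mathcal T$ proves the lemma. ∎

### 4.4. Compactness

**Proposition 4.1.** *Fix $\gamma$, $M$, and $\delta$. Let $g$ range over a family bounded in $C^\infty(\mathbb T)$ and bounded away from zero. For the $\delta$-regular flows, $h|_S-R_0$, $-P$, and $s-g$ have uniform positive lower bounds. All derivatives of $s$ and $W$ are uniformly bounded.*

*Proof. Step 1: shock strength.* By (4.1) and Lemma 2.2, $s\ge R'$ for a fixed $R'>R_0$. On $S$,
$$\sin^2\theta=a^2+e_T^2<a^2+c^2-b^2.$$
The right side tends to $c_\infty^2=\sin^2(\arctan R_0)$ as $a\downarrow c_\infty$. Hence $a-c_\infty$, $h-R_0$, $\Sigma$, and $c^2-b^2$ are uniformly positive.

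*Step 2: ellipticity.* Lemmas 4.1 and 4.3 give $P\le-\min\{\delta,\eta\}$ in $\overline\Omega$.

*Step 3: distance from the body.* Fix $\xi_0\in\partial B$, with normal $\nu_0$ and $h_0=\xi_0\cdot\nu_0$. Let $z_1,z_2$ be normal and tangential Cartesian coordinates at $\xi_0$. Let $q_0$ be the midpoint of the interval $(\Sigma(h_0),\,h_0/(1+h_0^2))$, and put
$$\psi=-q_0z_1+N_1z_1^2-N_2z_2^2.$$
Near $\xi_0$ and outside $B$ we have $z_1\ge-Cz_2^2$. Choose $N_2$ large, then $N_1$ large, and then $d$ small. On $E=\{|\xi-\xi_0|\le d\}\setminus B$ we obtain $\psi\le-\varepsilon|\xi-\xi_0|^2$, and on $E\cap\Omega$ we obtain $A:D^2\psi>0$.

Suppose $W(\xi_0)\le d$, and consider a minimum point of $W-\psi$ on $E$. There $W=O(d)$. The point is not in $\Omega$, by the equation. It is not outside $S$, since $D\psi\neq0$.

If it lies on $S$, then $D\psi=-|D\psi|\nu$ and $|D\psi|\le\Sigma(\xi\cdot\nu)$. For small $d$, this contradicts $q_0>\Sigma(h_0)$. If it lies on $\partial B$, then $DW-D\psi$ is a nonnegative multiple of $\nu$, and
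$$0=p\cdot\nu\le-h_0+(1+h_0^2)q_0+O(d)<0.$$
So the minimum lies on $\{|\xi-\xi_0|=d\}$, and $W(\xi_0)\ge\varepsilon d^2$. Thus $W$ is uniformly positive on $\partial B$. Since $DW$ is bounded, $s-g$ is uniformly positive.

*Step 4: regularity.* Lemma 4.4 bounds $W$, and hence $s$, in $C^{1,\alpha}$. Therefore $W_r\le-\varepsilon$ in a fixed neighborhood of $S$. There we use $(W,\vartheta)$ as coordinates and $r$ as the unknown. This gives a uniformly elliptic quasilinear equation with a fixed boundary. The boundary condition
$$|DW|=\Sigma(-\xi\cdot DW/|DW|)$$
is uniformly oblique, because changing $\partial r/\partial W$ changes only the length of $DW$.

Linearize this condition at a boundary point. On a half-disc of radius $d$, the remainder has $C^{1,\alpha}$ norm at most $Cd^\alpha[D^2r]_\alpha+C\|r\|_{C^2}+C$. For small $d$, the Schauder estimate for oblique problems [16, §6.7] and interpolation absorb these terms. The slip condition is linear and oblique. We thus obtain $C^{2,\alpha}$ bounds everywhere, and tangential difference quotients give the higher bounds. ∎

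## 5. Linearized Problem and Continuation Scheme

Use $r=(1-z)g+zs$ to identify $\overline\Omega$ with $[0,1]\times\mathbb T$, and let $\tilde W$ be the pull-back of $W$. Let $X$ be the space of pairs $(s,\tilde W)$ of class $C^{2,1/2}$ with $\tilde W|_{z=1}=0$. On the open set where $s>g$, $P<0$, and $h|_S>R_0$, define
$$\mathcal F(g;s,\tilde W)=\big(A:D^2W,\ \ p\cdot\nu|_{\partial B},\ \ (W_\nu+\Sigma(h))|_S\big)\in C^{1/2}\times C^{1,1/2}\times C^{1,1/2}.$$
This map is real-analytic. By the bootstrap in Step 4 above, its zeros are smooth, so they are exactly the flows. A flow is *nondegenerate* if the derivative $\mathcal F'$ in $(s,\tilde W)$ is invertible there.

**Proposition 5.1.** *At every flow, $\mathcal F'$ is Fredholm of index zero. If $S$ is convex and $u_1\ge c$ in $\Omega$, the flow is nondegenerate.*

*Proof.* The variation of $W$ at fixed $\xi$ is $y=\dot{\tilde W}-z\dot sW_r$. Since $W_r\ne0$ on $S$, this identifies $X$ with $C^{2,1/2}(\overline\Omega)$. The normal displacement of $S$ is $y/\Sigma$. In terms of $y$, the operator $\mathcal F'$ has principal parts
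$$A:D^2y,\qquad -(\nu+h\xi)\cdot Dy,\qquad y_\nu-(k\Sigma'/\Sigma)\,y_\tau.$$
This is a regular oblique derivative problem, so it has index zero [16, §6.7].

Let $y$ be in the kernel. For $\psi\in C^1(\mathbb R^2)$, integration by parts shows that
$$\int_\Omega\big((\rho p+\rho_\infty\xi)\cdot D\psi-2(\rho u_1-\rho_\infty)\psi\big)+\int_{\partial B}\rho_\infty h\psi=O(\|\mathcal F\|).$$
So the derivative of the left side in the direction $y$ vanishes. On $S$ we have $\rho u-\rho_\infty e=(\rho-\rho_\infty)(e-an)$, which gives
$$\rho p+\rho_\infty\xi=-\Theta\Sigma k\,\tau,\qquad \rho u_1-\rho_\infty=\Theta\Sigma,\qquad \Theta(h):=\rho/h.$$
Put $\zeta=J^\top Dy$, $\mathsf M=\rho(I-u\otimes u/c^2)$, and $\mathbf j=\mathsf M(ye+\zeta)$. The variation of $\rho u$ is $-\mathbf j$. Hence
$$\int_\Omega(J\mathbf j\cdot D\psi-2\mathbf j_1\psi)+\int_S\Theta y\,(k\psi_\tau+2\psi)=0. \tag{5.1}$$

Take $\psi=y|y|$. The mixed interior terms cancel. If $\kappa$ is the curvature of $S$, then $h_\tau=\kappa k$ and $k_\tau=1-\kappa h$. Integrating by parts on $S$, we obtain
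$$\int_\Omega2|y|\big(\zeta\cdot\mathsf M\zeta-\mathsf M_{11}y^2\big)+\frac23\int_S\Theta\Big(2+\kappa\Big(h-k^2\frac{\Theta'}{\Theta}\Big)\Big)|y|^3=0. \tag{5.2}$$
By (2.4)–(2.5),
$$h-k^2\frac{\Theta'}\Theta=\frac{1+r^2}h\Big(\sin^2\theta-\frac{e_T^2}{c^2-b^2}(a^2-b^2)\Big).$$
This is positive because $e_T^2<c^2-b^2$ and $a\le\sin\theta$. Also $\zeta\cdot\mathsf M\zeta=\rho c^{-2}\,Dy\cdot ADy$ and $\mathsf M_{11}\le0$. Thus (5.2) forces $y=0$. ∎

**Corollary 5.1.** *Suppose the circular flows with $R_0<R\le R_1$ satisfy $u_1\ge c$. Then $r_b'>0$ on $(R_0,R_1]$. For $R<R_1$, the only flow past the disc of radius $r_b(R)$ with $W\le W_{R_1}$ is $W_R$.*

*Proof.* If $r_b'(R)=0$, differentiating the family in $R$ gives a nonzero kernel element. This contradicts Proposition 5.1. Since $r_b\to0$ at $R_0$, we get $r_b'>0$. Uniqueness follows from (4.1)–(4.2). ∎

The continuation scheme is the following lemma, proved in the Appendix.

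**Lemma 5.1.** *Let $\mathcal F(\lambda,x)$ be a real-analytic map from an open set $\mathcal U\subset\mathbb R\times X$ into a Banach space, with $\mathcal F_x$ Fredholm of index zero at its zeros. The closure in $\mathcal U$ of the set of nondegenerate zeros is a locally finite graph whose vertices have even degree.*

*Consequently, from a nondegenerate zero one can start in the direction of increasing $\lambda$ and follow a path of zeros that repeats no edge. This path either returns to its starting point from the other side, or eventually stays outside every compact subset of $\mathcal U$.*

## 6. Proof of Main Theorem I: Slender Cones

In this section we prove Theorem 3.2, which supplies the beginning of the curve. By Lemma 2.2, we can fix $R_1>R_0$ such that Corollary 5.1 applies and $r_b(R_1)<r_0:=R_0/2$. For $0\le\lambda\le1$, let $g_\lambda=1-\lambda+\lambda g$, with cross-section $B_\lambda$.

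In Steps 1–5 we consider an arbitrary sequence of $\delta$-regular flows past $tB_\lambda$ with $t\to0$. We pass to subsequences freely, and we write $m=\lim|B_\lambda|/\pi$. Since the sequence is arbitrary, the conclusions are uniform.

*Step 1: size of $W$.* Let $\bar r=t\max g_\lambda$ and $\psi=\bar r(\max s-r)$. Since $\psi$ is concave, $W-\psi$ attains its maximum on $\partial\Omega$. At a maximum on the body we would have
$$p\cdot\nu\ge-h+\bar r(1+r^2)h/r>0.$$
Hence $W\le\psi$. Comparing gradients at a farthest point of $S$ gives $\Sigma(\max s)\le\bar r$. Since $\max s\le1/\delta$, it follows that $s\to R_0$.

Thus $W\le W_{R_1}$ for small $t$. By (4.2), $W\le W_R$, where $R<R_1$ and $r_b(R)=\bar r$. Lemma 2.2 gives
$$W\le Ct^2\log(C/r),\qquad \limsup W/t^2\le CV. \tag{6.1}$$

*Step 2: the velocity tends to $e$.* Fix $r_1<R_0$. Take $0\le\chi<\delta$, supported in $\{r<R_0\}$, equal to a positive constant on $\{r\le r_1\}$, and with $\|\chi\|_{C^2}\le\eta$. Then $P+\chi<0$ on $\partial\Omega$, and hence in $\Omega$ by Lemma 4.3(a). So the equation is uniformly elliptic in $\{r\le r_1\}$.

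Lemma 4.4 with $d=t$, together with $W=o(t)$, shows that $DW\to0$ on the body. On $S$ we have $|DW|=\Sigma(h)\to0$. In two variables, each first derivative of a solution of $A:D^2W=0$ obeys the maximum principle [16, §12.2]. Hence $u\to e$ uniformly. For small $t$, it follows that $u_1>c$ and that both inequalities in (3.1) are strict.

*Step 3: the limit of $W/t^2$.* The interior estimate [16, Theorem 12.4] and (6.1) give
$$|DW|\le Ct^2r^{-1}\log(C/r)\qquad\text{for }2\bar r\le r\le r_0.$$
Together with the Schauder estimates, they also give $W/t^2\to\bar W$ in $C^2_{\rm loc}(\{0<r<R_0\})$. The $l$-th Fourier coefficient of $\bar W$ solves
$$(1-\beta^2r^2)Y''+Y'/r-l^2Y/r^2=0,\qquad |Y|\le CV.$$
For $l\neq0$, the logarithmic bound excludes the behavior $r^{-|l|}$ at the origin. So $Y$ vanishes at both ends of $(0,R_0)$, and $Y=0$ by the maximum principle. For $l=0$, $Y$ is a multiple of $V$. Thus $\bar W=m'V$.

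For fixed small $r'$, conservation of mass gives
$$\int_{\{r=r'\}}(\rho p+\rho_\infty\xi)\cdot\nu=2\rho_\infty t^2|B_\lambda|-2\int_{\Omega\cap\{r<r'\}}(\rho u_1-\rho_\infty).$$
The last integral is $t^2\big(O(r'|\log r'|)+o(1)\big)$. Here we use the gradient bound for $r\ge2\bar r$ and Step 2 for $r\le2\bar r$. Divide by $t^2$, let $t\to0$, and then let $r'\to0$. Since $V'\sim-1/r$, the left side tends to $2\pi\rho_\infty m'$. Hence $m'=m$.

*Step 4: position of the shock.* Given $0<\varepsilon<1$, define $R^\pm<R_1$ by $r_b(R^\pm)^2=(1\pm\varepsilon)mt^2$. Step 3 and Lemma 2.2 show that, for small $t$, on $\{r=r_0\}$,
$$W<W_R\quad(R^+\le R\le R_1),\qquad W>W_R\quad(R_0<R\le R^-).$$
Sweeping in $\{r\ge r_0\}$ with the last part of Lemma 4.2 gives
$$R^-\le s\le R^+. \tag{6.2}$$

*Step 5: convexity.* We count the zeros of a Hopf-type quadratic differential. Equip $\overline\Omega\cap\{r\ge r_0\}$ with the smooth metric $A^{-1}$. Map it conformally onto an annulus $\{z_0\le|z|\le1\}$, with $S$ sent to $\{|z|=1\}$. The tensor $D^2W$ is trace-free for this metric, so it equals $\operatorname{Re}(Q\,dz^2)$. The symmetry of the third derivatives of $W$ gives $|Q_{\bar z}|\le C|Q|$, where $C$ may depend on $t$.

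Differentiating (2.6) gives
$$D^2W\,\tau=-\kappa(\Sigma\tau+\Sigma'k\nu)\quad\text{on }S.$$
Thus $D^2W=-\kappa\Sigma\hat H$ on $S$, with $\hat H$ smooth, trace-free, and $\hat H(\tau,\tau)=1$. On either boundary circle, $\operatorname{Re}(z^2Q)$ is a negative multiple of $D^2W(\tau,\tau)$. So on $\{|z|=1\}$, the function $z^2Q$ is $\kappa$ times a smooth function with positive real part. On the inner circle $\operatorname{Re}(z^2Q)>0$, because $t^{-2}D^2W(\tau,\tau)\to mV'(r_0)/r_0<0$.

We can therefore choose a smooth real $\omega$, vanishing on the inner circle, such that $q=e^{i\omega}z^2Q$ is real on $\{|z|=1\}$. Extend $q$ by $q(z)=\overline{q(1/\bar z)}$. The extension is Lipschitz and satisfies $|q_{\bar z}|\le C|q|$. It has positive real part on both boundary circles of the doubled annulus.

By the similarity principle [23], $q$ is a holomorphic function times the exponential of a continuous function. The argument principle shows that $q$ has no zeros. Hence $\kappa$ never vanishes, and $\kappa>0$ because $S$ is a simple closed curve.

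By convexity, $\min s\le h\le\max s$ on $S$. Also $(\rho-\rho_\infty)/\rho_\infty=\sigma/b\sim M^2\Sigma(h)/\beta$. So (6.2) and Lemma 2.2 give (3.2).

*Step 6: existence and uniqueness.* Fix $t$ small. By Proposition 4.1, the $\delta$-regular flows past $tB_\lambda$, $0\le\lambda\le1$, form a compact set. Each of them satisfies (3.1) strictly. Each is nondegenerate by Steps 2 and 5 and Proposition 5.1. By the implicit function theorem, their number is independent of $\lambda$.

For $\lambda=0$, the circular flow with $R<R_1$ and $r_b(R)=t$ is $\delta$-regular. It is the only such flow, by Step 1 and Corollary 5.1. This proves Theorem 3.2. ∎

## 7. Proof of Main Theorem II: Global Continuation

By Section 6 and the implicit function theorem, the $\delta_0$-regular flows past $tB$, $0<t\le t_1$, form an arc of nondegenerate zeros of $\mathcal F(tg;\cdot)$ when $t_1$ is small. This arc satisfies (i).

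Continue from $t=t_1$ by Lemma 5.1, in the region $t>0$. By nondegeneracy, the initial arc meets the rest of the graph only at $t=t_1$. Since the path repeats no edge, it never enters that arc. It therefore eventually stays outside every compact set.

Let $\delta\le\delta_0$. By Theorem 3.2, all $\delta$-regular flows with $t$ sufficiently small lie on the initial arc. For the remaining ones, $t$ is bounded below and $t\max g\le1/\delta$. By Proposition 4.1, they lie in a compact set. So the path eventually contains no $\delta$-regular flow. Since $\delta$ is arbitrary and $c$ is bounded above and below, (ii) follows.

Suppose that the first alternative in (iii) fails. Then there is $R$ with $t\max g<r_b(R)$ along the whole curve. For small $\varsigma$ we have $W<W_R$ on $\overline\Omega$. By Lemma 4.2(a), this persists along the curve, so $s<R$. Now (ii) gives the second alternative. This proves Theorem 3.1. ∎

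## 8. Flows at Large Mach Number

### 8.1. Thin shock layers

Let $M\to\infty$. Consider flows with $s\le R$, where $R$ is fixed and $g$ lies in a family as in Proposition 4.1. By Lemma 4.1, $\phi$, $c$, and $\rho$ are uniformly positive, while $\rho_\infty\to0$. On $S$ it follows that
$$b\to0,\qquad c^2=\tfrac{\gamma-1}2a^2+o(1).$$
Hence $a$, $h$, $\Sigma$, and $c^2-b^2$ are uniformly positive, and $\Sigma'$ is bounded. By (2.4) and $e_T^2<c^2$,
$$\frac{s'^2}{s^2(1+s^2)}=\frac{e_T^2}{a^2}\le\frac{\gamma-1}2+o(1). \tag{8.1}$$
Integrating (2.3) on the sphere gives
$$2\int_\Omega\rho\phi=\rho_\infty\int_Sa\le2\pi\rho_\infty. \tag{8.2}$$
Thus $|\Omega|\to0$. By the Lipschitz bounds,
$$s-g\to0,\qquad W\to0\qquad\text{uniformly}. \tag{8.3}$$
Applied to $W_R$, Lemma 4.1 and (8.2) also show that $r_b(R)\to R$ for each fixed $R$.

*Proof of Theorem 3.3(ii).* The Lipschitz bound (8.1) passes to the uniform limit. So flows with $s\le R$ along a sequence $M\to\infty$ would imply $\Lambda(g)\le\frac{\gamma-1}2$. This proves the first assertion.

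Take $R=\max g+1$ and $M$ large, so that $r_b(R)>\max g$. As in Section 7, $s<R$ along the curve as long as $t\le1$. Hence $t$ never reaches $1$, and Theorem 3.1(ii) gives the second assertion. ∎

### 8.2. The crossflow on the body

**Lemma 8.1.** *Fix $\delta$, and let $g$ range over a family as in Proposition 4.1. As $M\to\infty$, all $\delta$-regular flows satisfy, uniformly on $\partial B$,*
$$|v|\le|e_T|+o(1),\qquad P\le e_T^2-\tfrac{\gamma-1}2a^2+o(1).$$
*Here $a$ and $e_T$ are the quantities (2.4) for $\partial B$.*

*Proof.* Take a sequence of flows with $M_j\to\infty$, convergent bodies $B_j$, and points $\xi_j\in\partial B_j$ tending to $\xi_0$. By §8.1 and Lemma 4.3, the equations are uniformly elliptic.

Let $v_\infty=e_TT+an$ be the upstream crossflow at $\xi_0$, in the frame of the limiting body. Define
$$w_j=v_\infty-J(\xi_0)^\top DW_j.$$
Identify the plane spanned by $T,n$ with $\mathbb C$, suitably oriented. Then the maps $w_j$ are bounded and $K$-quasiregular with $K$ fixed. By (8.3), $w_j=v+O(|\xi-\xi_0|)+o(1)$.

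Up to errors that tend to zero with $|\xi-\xi_0|$ and $1/j$, the values of $w_j$ are restricted as follows:

- All values lie in the disc $\Delta=\{|w|^2\le\frac{\gamma-1}{\gamma+1}|v_\infty|^2\}$, because $P<0$.
- On the body, they lie on the line $\mathbb RT$.
- On the shock, they lie on the circle $\mathcal C=\{|w|^2=w\cdot v_\infty\}$, because $b\to0$.

Put
$$E_0=\{|w|^2\le w\cdot v_\infty,\ \ w\cdot n\le0\},\qquad E=\Delta\cap(\mathbb RT\cup\mathcal C\cup E_0).$$
The only bounded complementary component of $\mathbb RT\cup\mathcal C\cup E_0$ has the point $v_\infty\notin\Delta$ on its boundary. Hence $\mathbb C\setminus E$ is connected.

We first claim that every limit of values $w_j(\xi_j')$ with $\xi_j'\to\xi_0$ belongs to $E$. Let $q\notin E$. By Runge's theorem, there is a polynomial $\Pi$ with $\operatorname{Re}\Pi<0$ on $E$ and $\operatorname{Re}\Pi(q)>0$. On a small fixed disc about $\xi_0$, and for large $j$, the function $(\operatorname{Re}\Pi(w_j))_+$ vanishes near $\partial\Omega_j$.

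The real part of a $K$-quasiregular map solves a uniformly elliptic equation in divergence form [1, §16.1]. So this function, extended by zero, is a bounded subsolution. Its $L^2$ norm tends to zero because $|\Omega_j|\to0$. By local boundedness [16, Theorem 8.17], it tends to zero uniformly near $\xi_0$. This proves the claim.

Now rescale about $\xi_j$ by the length of the radial segment from $\xi_j$ to $S_j$. Both boundaries are uniformly Lipschitz radial graphs, so Lemma 4.4 applies at both ends of the segment and in between. A subsequence of the rescaled maps converges uniformly on the closed segment, and locally uniformly on a connected neighborhood of the open segment.

The limit is quasiregular, with values in $E$. If it is nonconstant, it is an open map [1, §5.5]. Its values then lie in the closure of the interior of $E$, hence in $E_0$. If it is constant, its values at the two ends show that it lies in $\mathbb RT\cap\mathcal C\subset E_0$.

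On $E_0$ we have $|w|^2\le e_T\,w\cdot T$, so $|w|\le|e_T|$. This proves the first estimate. The second follows from
$$P=\tfrac{\gamma+1}2|v|^2-\tfrac{\gamma-1}2(e_T^2+a^2)+o(1).\qquad∎$$

*Proof of Theorem 3.3(i).* Fix $0<R_1<1$ with $(1-R_1^2)^2>(\gamma-1)R_1^2$. By Lemma 2.1, the circular flows with $R\le R_1$ satisfy
$$u_1\ge1-R_1^2,\qquad c^2\le c_\infty^2+(\gamma-1)R_1^2.$$
So Corollary 5.1 applies for large $M$.

Join the constant $R_1/2$ to the constant $\max g$, and then join $\max g$ linearly to $g$. The inequality $\Lambda<\frac{\gamma-1}2$ holds along this path. Approximating the path in the span of $1$ and $g$, we obtain a polynomial path $g_\lambda>0$ with the same property, $g_0=R_1/2$, and $g_1=g$.

By (2.4), we can choose $\delta$ such that $1/\delta>\max\{R_1,\max_{\lambda,\vartheta}g_\lambda\}$ and
$$e_T^2-\tfrac{\gamma-1}2a^2\le-2\delta\qquad\text{on every }\partial B_\lambda.$$
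Fix $M$ large. Let $\mathcal K$ be the set of $\delta$-regular flows past $B_\lambda$, $0\le\lambda\le1$. It is compact by Proposition 4.1. By (8.3) and Lemma 8.1, each of its members satisfies (3.1) strictly.

At $\lambda=0$, the circular flow with $R<R_1$ and $r_b(R)=R_1/2$ is nondegenerate. It belongs to $\mathcal K$, since $-P=c^2\ge\frac{\gamma-1}2\sin^2\theta\ge2\delta$ on the body. Any member of $\mathcal K$ with $\lambda=0$ satisfies $W\le W_{R_1}$, by (8.3), (2.8), and $r_b(R_1)\to R_1$. So Corollary 5.1 shows that there is no other.

Follow the path of Lemma 5.1 from this flow. In either alternative of that lemma it leaves $\mathcal K$, and it can do so only at $\lambda=0$ or $\lambda=1$. Returning to $\lambda=0$ within $\mathcal K$ would repeat the first edge. Hence the path reaches $\lambda=1$, and (8.3) completes the proof. ∎

### 8.3. Proof of Theorem 3.4

At the circular flow $W_R$, the linearized problem separates. For $y=Y(r)\cos l\vartheta$ it takes the form
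$$\mathcal L_RY=\mu\,c^2r^{-2}Y,\qquad \mu=l^2, \tag{8.4}$$
where $\mathcal L_R$ is the radial linearization of $A:D^2W$. Since $k=0$ on both circles, the boundary conditions are Robin conditions independent of $l$. Thus (8.4) is a regular Sturm–Liouville problem in $\mu$. Its largest eigenvalue $\mu_1(R)$ is algebraically simple and analytic in $R$.

For $R$ near $R_0$, we have $\mu_1(R)<0$. Indeed, for a radial eigenfunction, the derivation of (5.2) gives the same identity with $\mu\int_\Omega\rho r^{-2}|Y|^3$ added on the left. Since $u_1>c$, this excludes $\mu\ge0$.

We next find $R$ with $\mu_1(R)>1$. Let $\varepsilon=b(1)$ be the speed behind a normal shock, so $\varepsilon\to0$ as $M\to\infty$. Choose $R=\tan\theta_S$ with $\cos\theta_S=\varepsilon$. In the variable $\theta$, the circular flow satisfies
$$(1-\phi'^2/c^2)(\phi''+\phi)+\phi'\cot\theta+\phi=0,\qquad \phi(\theta_S)=\varepsilon,\quad \phi'(\theta_S)=-b(\sin\theta_S)\sim-\varepsilon,$$
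with $c$ bounded below. So $\phi/\varepsilon$ converges to the solution of
$$(\sin\theta\,\phi_0')'+2\sin\theta\,\phi_0=0,\qquad \phi_0(\pi/2)=1,\quad\phi_0'(\pi/2)=-1.$$
While $\phi_0'<0$, we have $\sin\theta\,\phi_0'\ge-1+2\cos\theta$. Hence $\phi_0'$ has a first, simple zero $\theta_0\in[\pi/3,\pi/2)$, and the cone angles tend to $\theta_0$.

For the variation $\dot\phi=-y\cos\theta$, the boundary conditions are $\dot\phi'=0$ on the body and
$$\sigma\dot\phi'=\big(\phi''+b'(a)\cos\theta_S\big)\dot\phi$$
on the shock. Since $\sigma\to1$ and the coefficient on the right tends to zero, (8.4) converges to the Neumann problem
$$(\sin\theta\,Y')'+2\sin\theta\,Y=\mu Y/\sin\theta\qquad\text{on }(\theta_0,\pi/2).$$
Its largest eigenvalue exceeds $1$, because the test function $Y=\sin\theta$ gives
$$\int_{\theta_0}^{\pi/2}\Big(2Y^2-Y'^2-\frac{Y^2}{\sin^2\theta}\Big)\sin\theta\,d\theta=\cos\theta_0-\cos^3\theta_0>0.$$

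Fix $M$ large. The analytic function $\mu_1-1$ then changes sign at some $R_c$. At some smaller $R$, $\mu_1$ vanishes. The eigenfunction there is a multiple of $\partial_RW_R$, since both satisfy the same ordinary differential equation and shock condition. The body condition then gives $r_b'(R)=0$. So $R_c$ lies beyond the first critical point of $r_b$.

Restrict to functions even in $\vartheta$. Treat the radius of the body as an additional unknown, and prescribe the mean of $s$ to be $R$. The circular flows form a trivial branch, and the linearization still has index zero.

It has no radial kernel. Indeed, $\dot s=0$ gives $Y(R)=Y'(R)=0$, so $Y=0$. The variation of the body radius then vanishes because $p_r'(r_b)\ne0$. Near $R_c$, the modes $l\ge2$ have no kernel either. At $R_c$ the kernel is therefore one-dimensional and lies in the mode $l=1$.

Lyapunov–Schmidt reduction gives a scalar equation $z\,\Psi(R,z)=0$, where $z$ is the amplitude of this mode. Here $\Psi(R,0)$ is the Schur complement of (8.4) at $\mu=1$. By algebraic simplicity, it is a nonvanishing multiple of $\mu_1(R)-1$, so it changes sign at $R_c$. The intermediate value theorem gives solutions with $z\ne0$ and $(R,z)\to(R_c,0)$. These flows are not axisymmetric. ∎

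## Appendix: Analytic Continuation

For completeness we prove Lemma 5.1, following the ideas of [3, 11].

Near any zero, Lyapunov–Schmidt reduction replaces $\mathcal F=0$ by $f(\lambda,z)=0$, where $f:\mathbb R\times\mathbb R^N\to\mathbb R^N$ is analytic. The nondegenerate zeros are those with $\det f_z\ne0$.

The complexified germ $\{f=0\}$ has finitely many irreducible components. By the implicit function theorem, each component on which $\det f_z\not\equiv0$ is a curve. On such a curve, the determinant vanishes locally at most at the base point.

If the curve is not invariant under complex conjugation, its only nearby real point is the base point. If it is invariant, conjugation lifts to an antiholomorphic involution of its injective Puiseux parametrization. Its real points then form a single arc through the base point. So a finite, even number of half-arcs of nondegenerate zeros ends at each point of the closure. This proves the first assertion.

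Subdivide the graph into compact edges, with the starting point as a vertex of degree two. Since all degrees are even, a path that repeats no edge can be extended whenever it arrives at any other vertex. It therefore either closes up or uses infinitely many edges. A compact set meets only finitely many edges, which proves the second assertion. ∎
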